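\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sA}{\mathscr A}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title[Shrinking solitons with large second Betti number]
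{Four-Dimensional Shrinking Ricci Solitons with Arbitrarily Large Second Betti Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every sufficiently large integer $N$ is the second Betti number
of a complete, simply connected, asymptotically conical gradient shrinking
Ricci soliton of dimension four. These solitons are not K\"ahler, and their
isometry groups are one-dimensional. Each of them models a finite-time
singularity of the Ricci flow on a closed four-manifold.

We insert a small Gibbons--Hawking space, whose $N$ centers form a regular
polygon, at the vertex of a flat Gaussian cone. The quadratic potential of
the cone dilates the polygon. One more center, of the opposite orientation,
attracts the vertices and balances this dilation. The linearized equation is
triangular with respect to three scales, and its polygonal block is inverted
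by Newtonian potentials with only logarithmic losses in $N$. We also find the
soliton constant to leading order and identify the curvature blow-up limits.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Shrinking solitons and singularity models}

A gradient shrinking Ricci soliton, or \emph{shrinker}, is a complete
Riemannian manifold $(M,g)$ with a function $f$ such that
\begin{equation}\label{eq:soliton}
 \Ric(g)+\nabla^2f=\lambda g,\qquad \lambda>0.
\end{equation}
Shrinkers generate self-similar Ricci flows and arise as blow-up limits of
finite-time singularities \cite{Nab10,EMT11}. The basic example is the
Gaussian shrinker, which is flat space with $f=\lambda r^2/2$. A shrinker is
\emph{asymptotically conical} if its blow-downs converge, smoothly away from
the vertex, to a cone over a closed manifold.

In dimensions two and three, all shrinkers are quotients of Euclidean spaces,
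round spheres or round cylinders. The four-dimensional classification is a
central problem of the subject; see the surveys \cite{Cao10,Bam21}. Up to
quotients, the noncompact examples known to us are $\R^4$, $S^3\times\R$,
$S^2\times\R^2$, the soliton of Feldman, Ilmanen and Knopf on the blow-up of
$\C^2$ \cite{FIK03}, and the soliton of Bamler, Cifarelli, Conlon and Deruelle
on the blow-up of $\C\times\mathbb{CP}^1$ \cite{BCCD24}. There are no further
noncompact K\"ahler examples \cite{CDS24,BCCD24,LW23}.

\subsection{Non-K\"ahler shrinkers and the relation to earlier constructions}

Every example in this list is K\"ahler or splits off a line, and has
$b_2\le2$. This leaves two questions. Is every asymptotically conical
four-dimensional shrinker K\"ahler? Do noncompact four-dimensional shrinkers
have only finitely many topological types? We answer both in the negative.

In higher dimensions, non-K\"ahler asymptotically conical shrinkers were
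constructed by Angenent and Knopf as doubly warped products \cite{AK22}. In
dimension four, infinitely many closed manifolds were recently shown to carry
positive Einstein metrics, by Ozuch, Li--Sun, Broder--Lafuente and Chu--Stern
\cite{Ozu26,LS26,BL26,CS26}. These solve \eqref{eq:soliton} with $f$ constant,
which is impossible on a complete noncompact manifold.

One may try to resolve the Gaussian cone $\R^4/\Z_k$ by a Gibbons--Hawking
space \cite{GH78}. This meets the obstruction found by Biquard for Einstein
orbifolds \cite{Biq13} and studied for solitons by Deruelle and Ozuch
\cite{DO24}. On a Gaussian cone the obstruction never vanishes. We cancel it
by adding a Taub--NUT center of the opposite orientation. The attraction of
oppositely oriented centers is familiar from Kaluza--Klein theory
\cite{GP83}, and Brendle and Kapouleas used the interaction of oppositely
oriented Eguchi--Hanson spaces to construct an ancient Ricci flow
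\cite{BK17}. Collapsed Gibbons--Hawking regions appear in the hyperk\"ahler
gluing constructions \cite{GW00,Fos19}. In general relativity, an attraction
is balanced against a cosmological constant in the static solutions with many
black holes of \cite{LR26,McC26}.

The plan of our construction comes from the work of Xue and Zhan on vortex
patches \cite{XZ26}. They place a small copy of a rotating polygonal
configuration at the center of the Rankine vortex. The quadratic stream
function of the background acts on it as a rigid rotation, which the motion
of the polygon can absorb. Dihedral symmetry and a triangular linearization,
augmented by the angular velocity, then give an exact solution. Here the
Gaussian potential replaces the Rankine stream function, dilation replaces
rotation, and the soliton constant replaces the angular velocity. No result
of \cite{XZ26} is used in the proofs.

\subsection{Main results}

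\begin{theorem}\label{thm:main}
There is $N_0$ such that, for every integer $N\ge N_0$, there exists a smooth
complete four-dimensional shrinker $(M_N,g_N,f_N)$ with the following
properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The manifold $M_N$ is simply connected and spin, and $b_2(M_N)=N$. Its
intersection form has one positive and $N-1$ negative directions.
\item The shrinker is asymptotically conical. It has one end, diffeomorphic
to $(0,\infty)\times S^3/\Z_{N-1}$.
\item The holonomy group is $SO(4)$. In particular, $g_N$ is not a product
and is not K\"ahler for either orientation.
\item The identity component of the isometry group is a circle.
\end{enumerate}
\end{theorem}

As far as we know, these are the first non-K\"ahler asymptotically conical
shrinkers in dimension four. Stolarski proved that every asymptotically
conical shrinker models a finite-time singularity of a Ricci flow on a closed
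manifold \cite{Sto22}. Hence Ricci flows on closed four-manifolds have smooth
asymptotically conical singularity models of infinitely many homotopy types.

The proof also describes the metrics. We normalize them by the size of the
polygon, and let $g_0$ be the explicit metric \eqref{eq:g0}.

\begin{proposition}\label{prop:asymp}
As $N\to\infty$, the soliton constant $\lambda_N$ and the metric satisfy
\[
 \lambda_N=\frac2N+O(N^{-4/3}),\qquad
 \sup_{M_N}|g_N-g_0|_{g_0}=O(N^{-4/5}).
\]
The asymptotic volume ratio is $(1+o(1))/N$. The circle has $N+1$ fixed
points $q_0,\dots,q_N$. The pointed manifolds $(M_N,N^2g_N,q_0)$ and
$(M_N,N^2\log N\,g_N,q_j)$, $j\ge1$, converge in $C^3_{\rm loc}$ to
Taub--NUT spaces of opposite orientations.
\end{proposition}

\begin{remark}\label{rem:logs}
In \cite{XZ26} the polygon is fixed before the small parameter is chosen.
Here the only small parameter is
\[
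 \eps:=1/N,
\]
so all estimates must be uniform in the polygon. Constants $C,c>0$, and those
implicit in $O(\cdot)$ and $\asymp$, are independent of $N$. We write
$A\lesssim B$ if $A\le C(\log N)^CB$, and we always assume that $N$ is large.
\end{remark}

\subsection{Proof strategy and the three scales}

The manifold is a circle fibration over $\R^3$. The fibers collapse over the
vertices of a regular $N$-gon of radius one and, with the opposite
orientation, over its center. The geometry is Taub--NUT for $|x|\sim\eps$,
Gibbons--Hawking for $|x|\sim1$, and Gaussian for $|x|\sim\eps^{-1}$.

The polygonal Gibbons--Hawking metric $g_H$ is Ricci-flat and carries an
explicit function $u$ asymptotic to $r^2/2$. The starting point is the exact
identity
\begin{equation}\label{eq:core}
 \Ric(g_H)+\nabla^2(\lambda u)-\lambda g_H=\lambda\,\mathsf o,
 \qquad \mathsf o:=\nabla^2u-g_H .
\end{equation}
The tensor $\mathsf o$ is an infinitesimal dilation of the polygon. By
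dihedral symmetry it is the only obstruction on the polygonal scale. Its
squared norm is $4\pi$, while the Ricci tensor created by the extra center
has inner product $-8\pi\eps$ with it, to leading order. The two cancel when
$\lambda=2\eps$, which has the sign required for a shrinker.

Two points need care. First, the linearized operator of $g_H$ must be
inverted as the centers accumulate on a circle; we do this explicitly.
Second, the direct estimate for the contribution of the quadratic terms to
the obstruction is as large as the main term. The Bianchi identity improves
it by a factor $\eps$.

\textbf{Organization of the paper.}
Section~\ref{sec:setting} fixes the equations and notation.
Section~\ref{sec:template} studies the polygonal template, and
Section~\ref{sec:approx} builds the approximate soliton. The linear problem
is solved in Section~\ref{sec:linear} and the nonlinear one in
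Section~\ref{sec:nonlinear}. Section~\ref{sec:geometry} proves the main
results. The appendix contains two potential estimates.

\section{Circle-invariant metrics and functional setting}\label{sec:setting}

\subsection{The ansatz and its Ricci tensor}

On $\R^3$ we write $\pa$ and $\Delta$ for the Euclidean gradient and
Laplacian, identify vectors with one-forms, and set
\[
 \Gamma(x)=\frac1{2|x|},\qquad
 \cN F(x)=\frac1{4\pi}\int\frac{F(y)}{|x-y|}\,dy .
\]
Let $W>0$, let $B$ be a divergence-free field, and let $\eta$ be a connection
form with $d\eta=*B$ on a circle bundle whose fibers have period $2\pi\eps$.
Put
\[
 g[W,B]=W^{-1}\eta^2+W|dx|^2 .
\]
A circle-invariant tensor is determined by its components in the coframe
$(W^{-1/2}\eta,W^{1/2}dx_i)$, which are functions of $x$. We use these
components to identify tensors on different bundles. On invariant functions
the Laplacian of $g[W,B]$ is $W^{-1}\Delta$. The Kaluza--Klein formulas give
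\begin{equation}\label{eq:KK}
\begin{gathered}
 \Ric_{00}=\frac{\Delta W}{2W^2}+\frac{|B|^2-|\pa W|^2}{2W^3},\qquad
 \Ric_{0i}=\frac12\curl(W^{-2}B)_i,\\
 \Ric_{ij}=\frac{B_iB_j-\pa_iW\pa_jW}{2W^3}-\Ric_{00}\delta_{ij}.
\end{gathered}
\end{equation}

Let $W_0=\eps\Gamma$. Then $g[W_0,\pm\pa W_0]$ is flat $\R^4\setminus\{0\}$
and $x$ is a quadratic Hopf map. Suppose that near the origin $W=W_0+m$ and
$B=\pm\pa W_0+B'$, with $m$ and $B'$ smooth. With $q=m/W_0$,
\begin{equation}\label{eq:closing}
 g[W,B]=(1+q)\bigl(W_0^{-1}\eta^2+W_0|dx|^2\bigr)
 -\frac{2+q}{1+q}\,m\,(W_0^{-1}\eta)^2 .
\end{equation}
Here $\eta$ is the Hopf connection plus a smooth form on $\R^3$, and $x$,
$W_0^{-1}$ and $W_0^{-1}\eta$ are smooth on $\R^4$. So the metric extends
smoothly over one added point, which we call a \emph{center}. The two signs
give the two orientations.

\subsection{The linearized operator}

Let $\Delta_L=\nabla^*\nabla+\cdots$ be the Lichnerowicz Laplacian, and let
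$\beta h=-\dv h+\frac12d\tr h$. The linearization of the Ricci tensor
satisfies
\begin{equation}\label{eq:lin}
 2\Ric'(h)+\cL_{\beta h}g=\Delta_Lh .
\end{equation}
On a Ricci-flat manifold, $\beta\Ric'=0$ and
$\beta\Delta_L=\nabla^*\nabla\beta$, and $\Delta_L$ commutes with the trace
and with the Hessian \cite{Bes87}.

If $W$ is harmonic, then $g[W,\pa W]$ is hyperk\"ahler, with K\"ahler forms
$\omega_i=dx_i\wedge\eta+W*dx_i$ and complex structures $J_i$. A trace-free
symmetric tensor $h$ determines three anti-self-dual forms
\begin{equation}\label{eq:triple}
 \tfrac12\bigl(h(J_i\cdot,\cdot)-h(\cdot,J_i\cdot)\bigr)
 =v^i\wedge\eta-W*v^i,\qquad i=1,2,3 .
\end{equation}
This correspondence is parallel, is a constant multiple of an isometry, and
turns $\Delta_L$ into the Hodge Laplacian; see \cite{Biq13}. For invariant
$h$, we call the vector fields $(v^i)$ on $\R^3$ the \emph{triple} of $h$.

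\begin{lemma}\label{lem:hodge}
The form $\phi=v\wedge\eta-W*v$ is closed if and only if $\curl v=0$ and
$\dv(W^2v)=0$. Its Hodge Laplacian corresponds to the vector field
\begin{equation}\label{eq:hodge}
 W^{-1}\Bigl[\curl\curl v-W^2\pa\bigl(W^{-4}\dv(W^2v)\bigr)\Bigr].
\end{equation}
\end{lemma}

\begin{proof}
We have $d\phi=dv\wedge\eta-W^{-1}\dv(W^2v)*1$. Hence
\[
 |\phi|^2=2|v|^2,\qquad W|d\phi|^2=|\curl v|^2+W^{-4}\dv(W^2v)^2 .
\]
The volume form is $W\,dx\wedge\eta$, and the quadratic form of the Hodge
Laplacian on anti-self-dual forms is $2\int|d\phi|^2$. Varying $v$ gives
\eqref{eq:hodge}.
\end{proof}

We shall also use that $\dv(W^2\pa(K/W))=W\Delta K$ for every function $K$.

\subsection{Symmetry and local norms}

Let $p_j=(\cos2\pi j\eps,\sin2\pi j\eps,0)$, $1\le j\le N$. Let
$D_N\subset SO(3)$ be the group of the $2N$ rotations that preserve this
polygon. It fixes no nonzero vector, and the stabilizer of $p_j$ fixes only
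the multiples of $p_j$. Our data $W,B$ will be $D_N$-equivariant on a simply
connected base. Thus $D_N$ lifts, uniquely up to the circle action, to
isometries preserving $\eta$. From now on, \emph{invariant} means invariant
under all these lifts. They act on the index $i$ in \eqref{eq:triple} as on a
vector.

A positive function $s$ is a \emph{scale} for our metrics if, near each point
and after unwinding the circle if necessary, there is a coordinate unit ball
in which the metric divided by the value of $s^2$ at that point is uniformly
positive and has uniformly bounded derivatives of every order. We write
$|h|_{k,\alpha}(x)$ for the scale-invariant H\"older norm on this ball,
\[
 |h|_{k,\alpha}=\sum_{i\le k}s^i\sup|\nabla^ih|+s^{k+\alpha}[\nabla^kh]_\alpha,
 \qquad \alpha=\tfrac12 .
\]
Interior Schauder estimates hold uniformly in these norms.

\section{A polygonal Gibbons--Hawking template}\label{sec:template}

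\subsection{The template and its dilation}

Set
\[
 H(x)=\frac\eps2\sum_j\frac1{|x-p_j|},\qquad
 u(x)=\eps\sum_j|x-p_j|,\qquad g_H=g[H,\pa H].
\]
Then $H(0)=\frac12$ and $\pa H(0)=0$. Let $T$ be the closed
$\frac14$-neighborhood of the unit circle through the $p_j$, and define
\[
 d=\min_j|x-p_j|,\qquad d_0=\frac\eps{\log N},\qquad
 \rho=\max(d,d_0),\qquad \sigma=\frac d\rho\le1 .
\]
We call the balls $\{d\le d_0\}$ the \emph{cores}. Let $C_j$ be the convex
wedge on which $p_j$ is the nearest vertex. On $C_j$ one has
$|x-p_l|\ge\frac12|p_j-p_l|$. Summation gives
$H\asymp\eps/d+\log(1/\rho)$ on $T$. On bounded sets, therefore,
\begin{equation}\label{eq:H}
 c\,\sigma^{-1}\le H\lesssim\sigma^{-1},\qquad |\pa H|\le H/d,\qquad
 |\pa^2u|\le CH .
\end{equation}
The $j$-th term of $\pa u$ has size $\eps$. The sum of the other terms has
derivative $O(\log N)$ on $C_j$ and equals $c_Np_j$ at $p_j$, where
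$c_N=\eps\sum_l\sin(\pi l\eps)\to2/\pi$. Thus
\begin{equation}\label{eq:du}
 |\pa u-c_Np_j|\lesssim\rho\qquad\text{on }C_j .
\end{equation}

A scale for $g_H$ is
\begin{equation}\label{eq:scale}
 s=\rho\,(\log1/\rho)^{1/2}\ \text{ on }T,\qquad
 s=(1+|x|)^{1/2}\ \text{ off }T .
\end{equation}
Outside the cores this follows from $|\pa^kH|\le C_kH/d^k$. Near a core, the
substitution $x=p_j+d_0y$ turns $g_H$ into $\eps d_0$ times a
Gibbons--Hawking metric with fiber period $2\pi$ and potential
\begin{equation}\label{eq:coreblow}
 \Gamma(y)+m_N(y),\qquad m_N\to\frac1{2\pi}\ \text{ in }C^\infty_{\rm loc},
\end{equation}
and \eqref{eq:closing} applies.

For invariant tensors we put $(\psi,h)=\int_{\R^3}\langle\psi,h\rangle H\,dx$.
This is the $L^2$ product of $g_H$ divided by $2\pi\eps$.

\begin{lemma}\label{lem:o}
The tensor $\mathsf o=\nabla^2u-g_H$ is smooth, invariant, trace-free and
divergence-free, and $\Delta_L\mathsf o=0$. Its triple is $(\pa\varphi_i)$,
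where
\begin{equation}\label{eq:phi}
 \varphi=\frac{\pa u}{2H}-x=-\frac\eps{2H}\sum_j\frac{p_j}{|x-p_j|}.
\end{equation}
Moreover, $|\mathsf o|_{3,\alpha}\le C\rho^{-1}(1+|x|)^{-1}$, one has
$|\mathsf o|\ge cN$ on the cores, and
\begin{equation}\label{eq:norm-o}
 (\mathsf o,\mathsf o)=4\pi .
\end{equation}
\end{lemma}

The function $u$ and the tensor $\mathsf o$ are used on general Ricci-flat ALE
spaces in \cite{BH23}.

\begin{proof}
The function $|x-p_j|$ is smooth near the center over $p_j$, and
$H^{-1}\Delta u=4$. Since $g_H$ is Ricci-flat, this gives the first
assertions. The forms \eqref{eq:triple} of $\mathsf o$ are
$\frac12d(\iota_{\nabla u}\omega_i)-\omega_i$. Their terms containing $\eta$
are $d\varphi_i\wedge\eta$, which identifies the triple.

By \eqref{eq:H}, $\pa\varphi_i=\frac12\pa_iu\,\pa(1/H)+O(1)$, and
$|\pa(1/H)|\le C/\rho$ on bounded sets. On a core, $H\le C\eps/d$, and the
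nearest term of $\pa H$ dominates the sum of the others, which is $O(N)$.
Hence $|\pa(1/H)|\ge cN$ there, and \eqref{eq:du} gives the lower bound. At
infinity, with $q=\eps\sum_j(p_j\cdot x/|x|)^2$,
\[
 u=|x|+\frac{1-q}{2|x|}+O(|x|^{-2}),\qquad
 2H=\frac1{|x|}+\frac{3q-1}{2|x|^3}+O(|x|^{-4}),
\]
and these expansions can be differentiated. They give
$\mathsf o=O(|x|^{-2})$. Schauder estimates now bound the derivatives of
$\mathsf o$. The expansions also give
\[
 |\nabla u|^2-2u=H^{-1}|\pa u|^2-2u=-2|x|^{-1}+O(|x|^{-2}).
\]
By Bochner's formula, $H|\mathsf o|^2=\frac12\Delta(|\nabla u|^2-2u)$. The
divergence theorem yields \eqref{eq:norm-o}.
\end{proof}

\subsection{The augmented template operator}

Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,2]$ and
$\chi=1$ on $[3,\infty)$. Put
\[
 z=N\bigl(1-\chi(4d/d_0)\bigr)\mathsf o .
\]
This tensor is supported in the cores. Since
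$\int_{\{d\le d_0/2\}}H\,dx\asymp d_0^2$, Lemma~\ref{lem:o} gives
\begin{equation}\label{eq:z}
 |z|_{1,\alpha}\lesssim\rho^{-2},\qquad N\lesssim(z,\mathsf o).
\end{equation}
By \eqref{eq:H} and Lemma~\ref{lem:potential}, for fixed $R$,
\begin{equation}\label{eq:int}
 \int_{|x|\le R}H\rho^{-2}\,dx\lesssim1,\qquad
 \int_{|x|\le R}H\rho^{-3}\,dx\lesssim N .
\end{equation}

\begin{proposition}\label{prop:template}
Fix $R\ge2$. Let $\psi$ be an invariant symmetric tensor, supported in
$\{|x|\le R\}$, with $|\psi|_{1,\alpha}\le s^{-2}$. There are an invariant
tensor $h$ and a number $\mu$, both linear in $\psi$, such that
\[
 \Delta_L^{g_H}h-\mu z=\psi,\qquad |\mu|\lesssim1,\qquad
 |h|_{3,\alpha}\lesssim(1+|x|)^{-1/2}.
\]
\end{proposition}

\begin{proof}
Choose $\mu=-(\psi,\mathsf o)/(z,\mathsf o)$. Then $|\mu|\lesssim1$ by
\eqref{eq:z} and \eqref{eq:int}. After replacing $\psi$ by $\psi+\mu z$, we
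have $(\psi,\mathsf o)=0$ and $|\psi|_{1,\alpha}\lesssim\rho^{-2}$. We take
$\tr h=\cN(H\tr\psi)$, which is $\lesssim(1+|x|)^{-1}$ by
Lemma~\ref{lem:potential}.

Let $(a^i)$ be the triple of the trace-free part of $\psi$. Then
$|a^i|+d|\pa a^i|\lesssim\rho^{-2}$. Define successively
\begin{equation}\label{eq:cascade}
\begin{aligned}
 S_i&=H^{-1}\dv(Ha^i),& P_i&=\cN S_i,\\
 F^i&=Ha^i+H\pa P_i-P_i\pa H,& V^i&=\cN F^i,\\
 K_i&=\cN\bigl(2\pa H\cdot V^i-H^2P_i\bigr),\qquad& v^i&=V^i+\pa(K_i/H).
\end{aligned}
\end{equation}
The maps $S,P,K$ take values in $\R^3$ and are $D_N$-equivariant. Unless
infinity is mentioned, the estimates below are on $\{|x|\le2R\}$.

\medskip\noindent\emph{Step 1. Two consequences of orthogonality.}
We have $|S|\lesssim\rho^{-2}d^{-1}$. In particular $S\in L^2$, so $P$ is
continuous. Since $\varphi$ is bounded and $Ha^i=O(1/d)$ for fixed $N$, we may
integrate by parts in the identity $\sum_i\int Ha^i\cdot\pa\varphi_i=0$. This
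gives $\int HS\cdot\varphi=0$.

The second expression in \eqref{eq:phi} now gives $\sum_jp_j\cdot P(p_j)=0$.
By symmetry $P(p_j)$ is the same multiple of $p_j$ for every $j$. Hence
\begin{equation}\label{eq:Pzero}
 P(p_j)=0 .
\end{equation}
The first expression in \eqref{eq:phi} gives
\[
 \Bigl|\int S\cdot\pa u\Bigr|=2\Bigl|\int HS\cdot x\Bigr|
 =2\Bigl|\sum_i\int Ha^i_i\Bigr|\lesssim1 .
\]
By symmetry, $\int_{C_j}S=mp_j$ with $m$ independent of $j$. From
\eqref{eq:du} and $\int\rho|S|\lesssim1$ we obtain $Nc_N|m|\lesssim1$, that is,
\begin{equation}\label{eq:monopole}
 |m|\lesssim\eps .
\end{equation}

\medskip\noindent\emph{Step 2. Estimates for $P$ and $V$.}
For $y\in C_j$,
\[
 \Bigl|\frac1{|x-y|}-\frac1{|x-p_j|}\Bigr|\le\frac{d(y)}{d(x)\,|x-y|}.
\]
Thus \eqref{eq:monopole} and Lemma~\ref{lem:potential} imply
\[
 |P(x)|\le\frac{N|m|}{d(x)}+\frac1{d(x)}\,\cN\bigl(d|S|\bigr)(x)
 \lesssim\frac1{d(x)} .
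\]
On the ball $|x-p_j|\le2d_0$, apply the rescaled $W^{2,2}$ estimate for
$-\Delta P=S$, using this bound on the boundary sphere. The embedding
$W^{2,2}\subset C^{1/2}$ and \eqref{eq:Pzero} give the first of the estimates
\[
 |P|\lesssim\rho^{-1}\sigma^{1/2},\qquad
 |\pa P|\lesssim\rho^{-2}\sigma^{-1/2}.
\]
The second follows from the interior gradient estimate on balls of radius
$d/2$. Consequently $|F^i|\lesssim\rho^{-2}\sigma^{-3/2}$. At infinity,
$|P|+|x||\pa P|\lesssim|x|^{-1}$ and $|F^i|\lesssim|x|^{-3}$. By
Lemma~\ref{lem:potential}, $|V^i|\lesssim(1+|x|)^{-1/2}$ on $\R^3$.

Away from the vertices, $\dv F^i=HS_i+H\Delta P_i=0$. This also holds across
them, because $F^i=o(d^{-2})$. Hence $\dv V^i=0$ and $\curl\curl V^i=F^i$. It
follows that
\[
 \curl\curl v^i=F^i,\qquad
 \dv(H^2v^i)=2H\pa H\cdot V^i+H\Delta K_i=H^3P_i .
\]
So \eqref{eq:hodge}, applied to $v^i$, equals
$H^{-1}[F^i-H^2\pa(P_i/H)]=a^i$ away from the vertices.

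\medskip\noindent\emph{Step 3. Subtraction of the dilation.}
We have $|\Delta K|\lesssim\rho^{-1}\sigma^{-2}$, and
$|\Delta K|\lesssim|x|^{-5/2}$ at infinity. By Lemma~\ref{lem:potential},
$|\pa K|\lesssim\sigma^{-1}$. At infinity,
$|K|+|x||\pa K|\lesssim|x|^{-1/2}$. By symmetry, the mean of $K$ over the
sphere $|x-p_j|=d_0$ is $\kappa p_j$, with $\kappa$ independent of $j$.
Integrating $\pa K$ on this sphere and along rays from $p_j$, we find
\[
 |\kappa|\lesssim1,\qquad
 |K-\kappa p_j|\lesssim\rho\,(1+|\log\sigma|)\quad\text{on }C_j .
\]
Put $\kappa'=\kappa/c_N$ and $\widetilde K=K-\kappa'\pa u$. By \eqref{eq:H}
and \eqref{eq:du},
\[
 |\widetilde K|\lesssim\rho\,(1+|\log\sigma|),\qquad
 |\pa\widetilde K|\lesssim\sigma^{-1}.
\]
We define the trace-free part of $h$ by the triple
\[
 v^i-2\kappa'\pa\varphi_i=V^i+\pa(\widetilde K_i/H)+2\kappa'e_i .
\]
It solves the same equation, since $\Delta_L\mathsf o=0$. By \eqref{eq:H},
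the right-hand side is $\lesssim1+|\log\sigma|$. At infinity the left-hand
side is $\lesssim|x|^{-1/2}$.

A logarithmic point singularity is removable for $\Delta_L$ in dimension
four, so $\Delta_Lh=\psi$ everywhere. Schauder estimates finish the proof; in
the charts around the centers we use the $L^2$ norm of $h$ in place of its
supremum.
\end{proof}

\section{The approximate soliton and the three scales}\label{sec:approx}

\subsection{The opposite center}

Fix a smooth function $w$ and a smooth divergence-free field $b$ on
$\R^3\setminus\{0\}$, equivariant under all rotations preserving the unit
circle, such that
\begin{gather*}
 w=\Gamma\ \text{ for }|x|\le\tfrac12,\qquad
 w=-\Gamma\ \text{ for }|x|\ge2,\qquad w=0,\ b=0\ \text{ near }T,\\
 b=-\pa\Gamma\quad\text{for }|x|\le\tfrac12\text{ and for }|x|\ge2 .
\end{gather*}
Such a field $b$ exists because $*d\Gamma$ is exact on a solid torus around
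$T$. Define
\begin{equation}\label{eq:g0}
 g_0=g[H+\eps w,\ \pa H+\eps b].
\end{equation}
By \eqref{eq:closing}, this is a complete metric on a smooth manifold $M=M_N$
with centers $q_j$ over $p_j$ and an oppositely oriented center $q_0$ over the
origin. A scale for $g_0$ is obtained from \eqref{eq:scale} by setting
\[
 s=\max(|x|,\eps)\ \text{ for }|x|\le\tfrac12,\qquad
 s=N^{1/2}\ \text{ for }|x|\ge N .
\]
Let $Y$ be the horizontal lift of $2\chi(|x|)\,x\cdot\pa$. The metric $g_0$
has three models.

\smallskip\noindent\emph{The inner model.}
Let $g_{\rm TN}=g[\frac12+\eps\Gamma,-\eps\pa\Gamma]$, which is $\eps^2$ times
a fixed Taub--NUT metric. Near the origin, $H-\frac12$ and the radial
primitive of $*dH$ are $O(|x|^2)$. By \eqref{eq:closing},
\begin{equation}\label{eq:inner}
 |g_0-g_{\rm TN}|_{4,\alpha}\le Cs^2\qquad\text{for }|x|\le\tfrac12 .
\end{equation}

\smallskip\noindent\emph{The polygonal model.}
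On $T$ the metrics $g_0$ and $g_H$ agree locally. Off $T$, for
$\eps^{1/2}\le|x|\le N$, comparison of the data $W,B$ gives, in frame
components,
\begin{equation}\label{eq:middle}
 |(\Delta_L^{g_0}-\Delta_L^{g_H})h|_{1,\alpha}
 \le C\eps(1+|x|^{-1})\,s^{-2}|h|_{3,\alpha}.
\end{equation}

\smallskip\noindent\emph{The outer model.}
The metric $g_\infty=g[(1-\eps)\Gamma,(1-\eps)\pa\Gamma]$ is the flat cone
$\R^4/\Z_{N-1}$, with radius $r$ given by $r^2=2(1-\eps)|x|$. For $|x|\ge2$
the curvature forms of the two connections differ by $O(|x|^{-4})$. We
identify the bundles so that the connections differ by the primitive obtained
by radial integration from infinity. Then, for $|x|\ge3$,
\begin{equation}\label{eq:outer}
 Y=r\pa_r,\qquad |\nabla^k(g_0-g_\infty)|\le C_kr^{-4-k}.
\end{equation}

\subsection{The coupled equation}

Put $\delta=\frac1{10}$ and
\[
 \varpi=\min\{\max(|x|,\eps),N\}^{-\delta},\qquad
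 \vartheta=\min\{1,(N/|x|)^{1/4}\}.
\]
Let $\cX$ and $\cY$ be the Banach spaces of invariant symmetric tensors on $M$
with norms
\[
 \|h\|_\cX=\sup\varpi^{-1}\bigl(|h|+\vartheta^{-1}s|\nabla h|_{2,\alpha}\bigr),
 \qquad
 \|\psi\|_\cY=\sup\varpi^{-1}\vartheta^{-1}s^2|\psi|_{1,\alpha}.
\]
Elements of $\cX$ need not decay, so the asymptotic cone is allowed to change.
Since $s^2|\Rm(g_0)|_{1,\alpha}\le C\vartheta$, the operator
$\Delta_L:\cX\to\cY$ is uniformly bounded. From now on $\Delta_L$ and $\beta$
refer to $g_0$.

Let $Y_1=\eps^{1+\delta}\chi'(\eps|x|)Y$. For $g=g_0+h$, real unknowns
$\nu,\mu$, and a parameter $t$ with $|t-1|\le\eps^{1/4}$, we consider
\begin{equation}\label{eq:main}
 t\bigl(2\Ric(g)+\cL_{\beta h}g\bigr)+2\eps(\cL_Yg-2g)+\nu\cL_{Y_1}g=\mu z .
\end{equation}
If $\mu=0$, this says that
\begin{equation}\label{eq:Z}
 \Ric(g)+\tfrac12\cL_Zg=\lambda g,\qquad \lambda=\frac{2\eps}t,\qquad
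 Z=\lambda Y+\frac\nu tY_1+\beta h .
\end{equation}
There is thus no need to show that the gauge term vanishes. By
\eqref{eq:lin}, equation \eqref{eq:main} is equivalent to
\begin{equation}\label{eq:expanded}
 E_t+\sA(h,\nu,\mu)+(t-1)\Delta_Lh+Q=0,
\end{equation}
where
\begin{align*}
 E_t&=2t\Ric(g_0)+2\eps(\cL_Yg_0-2g_0),\\
 \sA(h,\nu,\mu)&=\Delta_Lh+2\eps(\cL_Yh-2h)+\nu\cL_{Y_1}g_0-\mu z,\\
 Q&=2tQ_0+t\cL_{\beta h}h+\nu\cL_{Y_1}h,\qquad
 Q_0=\Ric(g)-\Ric(g_0)-\Ric'(h).
\end{align*}
To localize $\mathsf o$ we use the cutoff
\[
 \chi_0(x)=\chi(N^{1/2}|x|)\bigl(1-\chi(N^{-1/2}|x|)\bigr).
\]

\begin{lemma}\label{lem:error}
One has $\|E_t\|_\cY\le C\eps$ and
\begin{equation}\label{eq:force}
 \bigl|(E_t,\chi_0\mathsf o)-16\pi\eps(1-t)\bigr|\lesssim\eps^2 .
\end{equation}
\end{lemma}

\begin{proof}
The tensor $\Ric(g_0)$ vanishes on $T$ and for $|x|\ge2$. Let $\mathsf R$ be
the derivative at $\tau=0$ of $\Ric(g[H+\tau w,\pa H+\tau b])$. For
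$|x|\le\frac12$, formulas \eqref{eq:KK} show that $H^3\mathsf R$ is bilinear
in $\pa H$ and $\pa\Gamma$, and that $\Ric(g_0)=\eps(H/W)^3\mathsf R$, where
$W=H+\eps\Gamma$. Since $\pa H(0)=0$,
\begin{equation}\label{eq:R}
 \mathsf R=O(|x|^{-1}),\qquad
 \Ric(g_0)=\eps\mathsf R+O(\eps^2|x|^{-2})\qquad\text{for }|x|\le2 ,
\end{equation}
with the corresponding bounds for derivatives. The estimate for
$\|E_t\|_\cY$ follows from this, from \eqref{eq:inner} for $|x|\le2\eps$, and
from \eqref{eq:outer}.

Locally $\mathsf R$ is a linearized Ricci tensor of $g_H$, so
$\mathsf R-\frac12(\tr\mathsf R)g_H$ is divergence-free. It is therefore
orthogonal to $\nabla^2u$; by \eqref{eq:R} there is no boundary term at the
origin. Since $\tr\nabla^2u=4$, we get
$(\mathsf R,\mathsf o)=\int H\tr\mathsf R\,dx$. By \eqref{eq:KK},
\[
 H\tr\mathsf R=-\frac{\Delta w}H-\frac{\pa H\cdot(b-\pa w)}{H^2}
 =\dv\frac{b-\pa w}H .
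\]
The field $b-\pa w$ vanishes for $|x|\ge2$ and equals $x/|x|^3$ near the
origin. Hence
\[
 (\mathsf R,\mathsf o)=-\frac{4\pi}{H(0)}=-8\pi .
\]
Next, $\cL_Yg_H-2g_H=2\mathsf o+\cL_{Y-\nabla u}g_H$. The last term is
orthogonal to $\mathsf o$, because $\mathsf o$ is divergence-free,
$\mathsf o=O(r^{-4})$ and $Y-\nabla u=O(r^{-3})$. Thus
$(\cL_Yg_H-2g_H,\mathsf o)=8\pi$ by \eqref{eq:norm-o}.

The main term is therefore $2t(-8\pi\eps)+2\eps\cdot8\pi$. Inserting $\chi_0$
changes it by $O(\eps^2)$. The frame components of $\cL_Yg_0$ and $\cL_Yg_H$
differ by $O(\eps)$. This difference and the remainder in \eqref{eq:R}
contribute $\lesssim\eps^2$.
\end{proof}

\section{The renormalized linear equations}\label{sec:linear}

\subsection{The inner equation}

\begin{lemma}\label{lem:inner}
There is $r_0\in(0,\frac18)$, independent of $N$, with the following
property. For $\psi\in\cY$ there is an invariant tensor $h_1$, linear in
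$\psi$, such that $\Delta_Lh_1=\psi$ and
$|h_1|_{3,\alpha}\le C\varpi\|\psi\|_\cY$ on $\{|x|\le2r_0\}$.
\end{lemma}

\begin{proof}
Put $x=\eps y$ and reverse the fibers. The inner model becomes the fixed
metric $g[W,\pa W]$, where $W=\frac12+\Gamma(y)$. Consider circle-invariant
tensors of class $C^{3,\alpha}$ that decay like $|y|^{-\delta}$, and sources
of class $C^{1,\alpha}$ that decay like $|y|^{-2-\delta}$, with scale
$1+|y|$. Between these spaces $\nabla^*\nabla$ is an isomorphism. This follows
by exhaustion from Kato's inequality and the barrier
\[
 \cN\bigl(W(1+|y|)^{-2-\delta}\bigr)\le C(1+|y|)^{-\delta}.
\]
The curvature is $O(|y|^{-3})$, so $\Delta_L$ is a compact perturbation of
$\nabla^*\nabla$. It is Fredholm of index zero, and so is its restriction to
invariant tensors.

Let $h$ lie in the kernel. Its trace is harmonic and decays, so it vanishes.
The forms \eqref{eq:triple} are harmonic, and their codifferentials are
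decaying harmonic one-forms on a Ricci-flat manifold. These vanish by
Bochner's formula and the maximum principle. Being anti-self-dual, the forms
are closed. By Lemma~\ref{lem:hodge}, $v^i=\pa(K_i/W)$ with $K_i$ harmonic on
$\R^3\setminus\{0\}$. Moreover, $K_i=O(|y|^{-1})$ at the origin and
$K_i=O(|y|^{1-\delta})$ at infinity. Thus $K_i$ is a combination of $1$ and
$W$, and $v^i=c_i\pa(1/W)$.

The kernel is therefore contained in the vector representation, which has no
nonzero $D_N$-invariant element. Let $\Pi$ be a bounded projection onto the
kernel that commutes with all rotations. It annihilates invariant tensors.
The estimate $\|h\|\le C(\|\Delta_Lh\|+\|\Pi h\|)$ now shows that $\Delta_L$
is invertible on invariant tensors, with a bound independent of $N$.

By \eqref{eq:inner}, the operator
$(1-\chi(|x|/r_0))(\Delta_L-\Delta_L^{g_{\rm TN}})$ has norm $O(r_0^2)$ between
these spaces. For small fixed $r_0$ we may add it to $\Delta_L^{g_{\rm TN}}$
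and still invert. Apply this inverse to $(1-\chi(|x|/r_0))\psi$.
\end{proof}

\subsection{The outer equation}

\begin{lemma}\label{lem:outer}
There is $R_0\ge6$, independent of $N$, with the following property. For
$\psi\in\cY$ there are an invariant tensor $h_2$ and a number $\nu$, linear in
$\psi$, such that $\sA(h_2,\nu,0)=\psi$ on $\{|x|\ge R_0\}$. Both $|\nu|$ and
the $\cX$-norm of $h_2$ on this set are at most $C\|\psi\|_\cY$.
\end{lemma}

\begin{proof}
We first replace $g_0$ by $g_\infty$ and $Y$ by $r\pa_r$, and lift to $\R^4$.
Let $y$ be $(2\eps)^{1/2}$ times the Euclidean coordinate, so that
$|y|^2\asymp\eps|x|$. On Cartesian components,
$\Delta_L+2\eps(\cL_Y-2)=2\eps\mathcal O$, where
\[
 \mathcal O=-\Delta_y+y\cdot\pa_y .
\]
Up to a common constant factor, the weights are
$\varpi=\min(|y|,1)^{-2\delta}$ and $\vartheta=\min(1,|y|^{-1/2})$, and the
scale is $\min(|y|,1)$. In this normalization $Y_1$ is $\zeta(|y|)\,y$, where
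$\zeta\ge0$ is a bump function of unit size supported on $|y|\asymp1$.

Let $\gamma=e^{-|y|^2/2}dy$, and let $\psi$ be an invariant source of norm
one. The constant tensor $\int\psi\,d\gamma$ is invariant. The
circle-invariant quadratic forms on $\R^4$ are spanned by $|y|^2$ and the
three components of the Hopf map. By dihedral symmetry, $\int\psi\,d\gamma$ is
a multiple of the identity. Since
\[
 \int\dv Y_1\,d\gamma=\int\zeta|y|^2\,d\gamma\asymp1,
\]
there is a unique $\nu=O(1)$ for which $\psi-\nu\cL_{Y_1}g_\infty$ has Gaussian
mean zero.

It remains to solve $\mathcal O\phi=\xi$ for a function $\xi$ of mean zero and
bounded weighted norm. As $|y|^{-2-2\delta}\in L^{4/3}_{\rm loc}$, the function
$\xi$ is bounded in the dual of $H^1(\gamma)$. The Gaussian Poincar\'e
inequality gives a solution $\phi$ of mean zero, bounded in $H^1(\gamma)$.
Interior estimates bound it on fixed annuli. The weak maximum principle, with
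the barriers $|y|^{-2\delta}$ on $|y|\le1$ and $1-|y|^{-1/2}$ on $|y|\ge2$,
gives $|\phi|\le C\varpi$.

On $|y|\ge2$ the derivatives $\pa_a\phi$ belong to $H^1(\gamma)$, by
Caccioppoli's inequality, and satisfy $(\mathcal O+1)\pa_a\phi=\pa_a\xi$. Since
\[
 (\mathcal O+1)|y|^{-1/2}\ge\tfrac12|y|^{-1/2},
\]
we get $|\pa\phi|\le C|y|^{-1/2}$ there. The function
\[
 (y,\tau)\longmapsto(-2\tau)^{-1/2}(\pa_a\phi)\bigl(y/\sqrt{-2\tau}\bigr),
 \qquad -1\le\tau\le-\tfrac12,
\]
solves a heat equation whose source is $O(|y|^{-1/2})$ in
$L^\infty_\tau C^\alpha_y$ on unit cylinders. The interior parabolic Schauder
estimate for such sources \cite{Bra69} gives
$|\pa\phi|_{2,\alpha}\le C|y|^{-1/2}$ for large $|y|$. For bounded $|y|$ we use
rescaled elliptic estimates. This solves the model problem.

The drift term has the same expression for $g_0$ and $g_\infty$. By
\eqref{eq:outer}, the difference of the two operators, multiplied by
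$\chi(3|x|/R_0)$, has norm $O(R_0^{-2})$. For large fixed $R_0$, a Neumann
series solves the perturbed problem with source $\chi(3|x|/R_0)\psi$.
\end{proof}

\subsection{The triangular system}

\begin{proposition}\label{prop:inverse}
There is a linear map $\mathscr R:\cY\to\cX\times\R^2$ such that
$\sA\mathscr R=I$ and $\|\mathscr R\|\lesssim1$.
\end{proposition}

\begin{proof}
Let $\|\psi\|_\cY=1$, and take $h_1,h_2,\nu$ from Lemmas~\ref{lem:inner}
and~\ref{lem:outer}. Let $\chi_1$ be a radial cutoff equal to one on
$\{|x|\le r_0\}$ and supported in $\{|x|<2r_0\}$. Let $\chi_2$ be a radial
cutoff equal to one on $\{|x|\ge2R_0\}$ and supported in $\{|x|>R_0\}$. Then
\[
 \psi'=\psi-\Delta_L(\chi_1h_1)-\sA(\chi_2h_2,\nu,0)
\]
is supported in $\{r_0\le|x|\le2R_0\}$, and $\|\psi'\|_\cY\le C$. Apply
Proposition~\ref{prop:template} to $\psi'$, obtaining $h_0$ and $\mu$. Set
\[
 \mathscr R_0\psi=(\chi_1h_1+\chi_2h_2+\chi_0h_0,\ \nu,\ \mu).
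\]
Then $\|\mathscr R_0\|\lesssim1$, and
\begin{align*}
 \sA\mathscr R_0\psi-\psi={}&-4\eps\chi_1h_1+2\eps(\cL_Y-2)(\chi_0h_0)\\
 &+(\Delta_L-\Delta_L^{g_H})(\chi_0h_0)+[\Delta_L^{g_H},\chi_0]h_0 .
\end{align*}
We estimate these terms in $\cY$, using
$|h_0|_{3,\alpha}\lesssim(1+|x|)^{-1/2}$. The first is $O(\eps)$. The second
and third are $\lesssim\eps^{1/2}$, the third by \eqref{eq:middle}. The
commutator is $\lesssim\eps^{\delta/2}$ where $|x|\asymp\eps^{1/2}$, and
$\lesssim\eps^{1/4-\delta/2}$ where $|x|\asymp N^{1/2}$. Hence
$\|\sA\mathscr R_0-I\|\le\frac12$, and we take
$\mathscr R=\mathscr R_0(\sA\mathscr R_0)^{-1}$.
\end{proof}

\section{The coupled fixed-point argument}\label{sec:nonlinear}

\begin{proposition}\label{prop:fixed}
For $|t-1|\le\eps^{1/4}$, equation \eqref{eq:main} has a smooth solution
$(h,\nu,\mu)$ that depends continuously on $t$ in $\cX\times\R^2$ and satisfies
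\begin{equation}\label{eq:size}
 \|h\|_\cX+|\nu|+|\mu|\lesssim\eps .
\end{equation}
\end{proposition}

\begin{proof}
Substitute $(h,\nu,\mu)=\mathscr R\psi$ in \eqref{eq:expanded}. The equation
becomes
\[
 \psi=-E_t-(t-1)\Delta_Lh-Q .
\]
Apart from $\nu\cL_{Y_1}h$, the tensor $Q$ is a sum of contractions of
$h\otimes\nabla^2h$ and $\nabla h\otimes\nabla h$, with coefficients depending
smoothly on $h$. We have $\sup\varpi=N^\delta$. On a ball
$\|\psi\|_\cY\le C\eps$, the right-hand side therefore has Lipschitz constant
$\lesssim\eps^{1/4}+\eps^{1-\delta}$. By Lemma~\ref{lem:error} it maps such a
ball into itself. The contraction principle gives a fixed point, continuous in
$t$. Equation \eqref{eq:main} is elliptic for small $h$, so the solution is
smooth.
\end{proof}

It remains to choose $t$ so that $\mu=0$.

\begin{proposition}\label{prop:balance}
Uniformly in $t$, the solution in Proposition~\ref{prop:fixed} satisfies
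\begin{equation}\label{eq:reduced}
 \mu\,(z,\mathsf o)=16\pi\eps(1-t)+O(\eps^{4/3}).
\end{equation}
Consequently $\mu=0$ for some $t=1+O(\eps^{1/3})$.
\end{proposition}

\begin{proof}
We pair \eqref{eq:expanded} with $\chi_0\mathsf o$. The field $Y_1$ vanishes
on the support of $\chi_0$.

\medskip\noindent\emph{Step 1. The terms controlled directly.}
By \eqref{eq:size}, $|h|_{3,\alpha}\lesssim\eps\varpi$. Since
$\Delta_L^{g_H}\mathsf o=0$,
\[
 |(\Delta_L^{g_H}h,\chi_0\mathsf o)|=|(h,[\Delta_L^{g_H},\chi_0]\mathsf o)|
 \lesssim\eps^{(3-\delta)/2}.
\]
Indeed, where $|x|\asymp\eps^{1/2}$, the commutator is $O(\eps^{-1})$ on a set
of measure $O(\eps^{3/2})$. Where $|x|\asymp N^{1/2}$, it is $O(N^{-3/2})$ on a
set of measure $O(N)$ for $H\,dx$.

By \eqref{eq:middle}, replacing $\Delta_L^{g_H}$ by $\Delta_L$ costs
$\lesssim\eps^{2-\delta/2}$. The term $2\eps(\cL_Yh-2h)$ contributes
$\lesssim\eps^2$. So does the part of $Q$ outside $T$, because
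$|Q|\lesssim\eps^2\varpi^2s^{-2}$. With Lemma~\ref{lem:error}, we obtain
\begin{equation}\label{eq:prelim}
 \mu\,(z,\mathsf o)=16\pi\eps(1-t)+\int_T\langle Q,\mathsf o\rangle H\,dx
 +O(\eps^{4/3}).
\end{equation}
On $T$ we have $|Q|_{1,\alpha}\lesssim\eps^2\rho^{-2}$. By \eqref{eq:int}, the
integral in \eqref{eq:prelim} is $\lesssim\eps$. This is not enough for
\eqref{eq:reduced}, but together with \eqref{eq:z} it gives
\[
 |\mu|\lesssim\eps^2 .
\]

\medskip\noindent\emph{Step 2. An improved bound for the Ricci tensor.}
On $T$ the background is Ricci-flat, $Y=0$, and
\[
 t\Delta_Lh=4\eps g+\mu z-Q .
\]
Since $\eps\lesssim\rho$, we get $|\Delta_Lh|_{1,\alpha}\lesssim\eps\rho^{-1}$.
The field $X=\beta h$ therefore satisfies
\[
 |\nabla^*\nabla X|_{0,\alpha}=|\beta\Delta_Lh|_{0,\alpha}\lesssim\eps\rho^{-2}
 \quad\text{in }T,\qquad |X|_{2,\alpha}\lesssim\eps\quad\text{near }\pa T .
\]
By Kato's inequality, we may compare $|X|$ with a constant plus a multiple of
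$\cN(H\rho^{-2}\mathbf 1_T)$. This potential is $\lesssim1$ by
Lemma~\ref{lem:potential}. Hence $|X|\lesssim\eps$, and Schauder estimates give
$|X|_{2,\alpha}\lesssim\eps$ on $T$. Returning to \eqref{eq:main}, we conclude
that
\begin{equation}\label{eq:improved}
 |\Ric(g)|_{1,\alpha}\lesssim\eps\rho^{-1},\qquad
 |\cL_Xh|\lesssim\eps^2\rho^{-1}\qquad\text{on }T .
\end{equation}
By \eqref{eq:int}, the term $\cL_Xh$ contributes $\lesssim\eps^2$ to
\eqref{eq:prelim}.

\medskip\noindent\emph{Step 3. The Bianchi identity.}
Let $\beta_g$ be the operator $\beta$ of the metric $g$. We have
$\beta_g\Ric(g)=0$, and $\beta\Ric'(h)=0$ on $T$. Thus, by
\eqref{eq:improved},
\[
 |\beta Q_0|=|(\beta-\beta_g)\Ric(g)|\lesssim\eps^2\rho^{-2}\qquad\text{on }T.
\]
Let $\chi_T$ be a fixed cutoff supported in the interior of $T$ and equal to
one near the unit circle. Then $\mathsf o=\nabla^2(\chi_Tu)+\mathsf o'$, with
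$|\mathsf o'|\le C$. Put $\bar Q=Q_0-\frac12(\tr Q_0)g_H$, so that
$\dv\bar Q=-\beta Q_0$. As $\mathsf o$ is trace-free,
\[
 \int_T\langle Q_0,\mathsf o\rangle H\,dx
 =\int_T\bigl(\langle\beta Q_0,d(\chi_Tu)\rangle
 +\langle\bar Q,\mathsf o'\rangle\bigr)H\,dx .
\]
By \eqref{eq:int}, this is $\lesssim\eps^2$ in absolute value. Now
\eqref{eq:prelim} gives \eqref{eq:reduced}.

The right-hand side of \eqref{eq:reduced} has opposite signs at
$t=1\pm\eps^{1/4}$. By continuity, $\mu$ vanishes for some $t$, and then
\eqref{eq:reduced} gives $t=1+O(\eps^{1/3})$.
\end{proof}

\section{Geometry and quantitative asymptotics}\label{sec:geometry}

We use three known results.
\begin{enumerate}[label=\textup{(\alph*)}]
\item \emph{Naber} \cite{Nab10}. If $g$ is complete with bounded curvature,
$Z$ is a complete vector field, and $\Ric(g)+\frac12\cL_Zg=\lambda g$ with
$\lambda>0$, then \eqref{eq:soliton} holds for some smooth $f$.
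\item \emph{Munteanu--Wang} \cite{MW17}. A noncompact shrinker whose Ricci
curvature tends to zero at infinity is asymptotically conical.
\item \emph{Conlon--Deruelle--Sun} \cite{CDS24}. A noncompact K\"ahler shrinker
of complex dimension two whose scalar curvature tends to zero at infinity is
the Gaussian shrinker or the Feldman--Ilmanen--Knopf soliton. In particular,
it has $b_2\le1$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $t$ as in Proposition~\ref{prop:balance}, and put $g_N=g_0+h$. Then
\eqref{eq:Z} holds. The metric is complete because it is uniformly equivalent
to $g_0$. The field $Z$ grows at most linearly, so it is complete. Since
$\Rm(g_0)$, $\nabla h$ and $\nabla^2h$ tend to zero at infinity, so does
$\Rm(g_N)$. By (a) and (b), $g_N$ is an asymptotically conical shrinker. Its
end is that of the outer model. This proves (ii).

The part of $M_N$ over the segment from $0$ to $p_j$ is an embedded sphere
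$\Sigma_j$. A deformation retraction of $\R^3$ onto the union of these segments
lifts to $M_N$. Thus $M_N$ is homotopy equivalent to a wedge of $N$
two-spheres. The poles of $\Sigma_j$ are centers of opposite orientations.
Hence the circle acts with the same weight on the normal fibers at both poles,
and $\Sigma_j\cdot\Sigma_j=0$. Near $q_0$ the spheres are distinct complex
lines, and they meet nowhere else. For a suitable orientation, therefore,
$\Sigma_j\cdot\Sigma_l=1-\delta_{jl}$. This form is even, so $M_N$ is spin. Its
eigenvalues are $N-1$, once, and $-1$. This proves (i).

The metric is not flat and its curvature tends to zero. So it is neither a
symmetric space nor a product. By (c), it is not K\"ahler for either
orientation. The classification of holonomy groups \cite{Bes87} gives (iii).

For (iv), the isometry group is compact, since it preserves the compact set on
which $|\Rm|$ is maximal. A maximal torus containing our circle fixes
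$q_0,\dots,q_N$ and has no other fixed points. Its isotropy representation
shows that its dimension is at most two.

Suppose that the dimension is two. The orbit space is then a simply connected
surface with nonempty boundary and one end, hence a closed half-plane. The
$N+1$ fixed points lie on its boundary line. The arcs between consecutive ones
correspond to a chain of $N$ invariant spheres; compare \cite{OR70}. Their
intersection matrix is tridiagonal with nonzero off-diagonal entries, so they
span a subspace of $H_2(M_N;\R)$ of dimension at least $N-1$. Every isometry
is isotopic to one that normalizes the torus. Such an isometry preserves or
reverses the chain, so its fourth power fixes this subspace pointwise.
However, the rotation through $2\pi/N$ permutes the classes $[\Sigma_j]$
cyclically, and its fourth power fixes a subspace of dimension at most four.
This is a contradiction.

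The identity component is therefore a circle, $SU(2)$ or $SO(3)$. In the last
two cases, our circle has one or two fixed points on each orbit of dimension
less than three, and none on the other orbits. Its fixed set is finite, so the
action has cohomogeneity one. There are then at most two singular orbits, and
hence at most four fixed points. Since there are $N+1$, this proves (iv).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:asymp}]
The expansion of $\lambda_N=2\eps/t$ follows from
Proposition~\ref{prop:balance}. By \eqref{eq:size},
\[
 |h|_{3,\alpha}\lesssim\eps^{1-\delta}=N^{-9/10}
\]
everywhere, which gives the estimate for $g_N-g_0$. The metric $g_0$ has
asymptotic volume ratio $1/(N-1)$, and $g_N$ is $(1+o(1))$-bi-Lipschitz to it.
The limit at $q_0$ follows from \eqref{eq:inner}. The limit at $q_j$ follows
from \eqref{eq:coreblow}, since $\eps d_0=(N^2\log N)^{-1}$.
\end{proof}

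\begin{remark}
If the solitons are rescaled so that $\lambda=\frac12$, the polygon has
diameter of order $N^{-1/2}$, and the extra center has size of order
$N^{-3/2}$. The argument does not give a value for $N_0$, and it does not
produce compact shrinkers. One could try to replace the Gaussian cone by a
compact orbifold soliton on the weighted projective plane
$\mathbb P(1,1,N-1)$. This would require a substitute for
Lemma~\ref{lem:outer} with sufficiently good dependence on $N$, which we have
not proved.
\end{remark}

\appendix

\section{Two potential estimates}

\begin{lemma}\label{lem:potential}
For fixed $R$ and $|x|\le R$,
\[
 \int_{|y|\le R}\frac{\rho^{-2}\sigma^{-3/2}(y)}{|x-y|}\,dy\lesssim1,\qquad
 \int_{|y|\le R}\frac{\rho^{-1}\sigma^{-2}(y)}{|x-y|^2}\,dy
 \lesssim\sigma(x)^{-1}.
\]
\end{lemma}

\begin{proof}
Outside the cores, $\sigma=1$. Decompose this region dyadically according to
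$\rho(y)\sim a$ and $|x-y|\sim r$. Each piece lies within distance $Ca$ of the
unit circle, so its volume is at most $Cr\min(r,a)^2$. Its contributions to
the two integrals are at most
\[
 Ca^{-2}\min(r,a)^2\qquad\text{and}\qquad C(ra)^{-1}\min(r,a)^2 .
\]
For fixed $a\ge d_0$, the sums over $r\le2R$ are $O(\log N)$. There are
$O(\log N)$ values of $a$.

For the core around $p_j$, put $\xi_j=|x-p_j|/d_0$. By scaling, its
contributions are at most $C\min(1,\xi_j^{-1})$ and
$C\min(\xi_j^{-1},\xi_j^{-2})$. For the vertex nearest to $x$, these are at
most $C$ and $C\sigma(x)^{-1}$. For the $l$-th nearest vertex, $l\ge2$, one has
$\xi_j\ge c\,l\log N$. So the remaining cores contribute $O(1)$ in total.
\end{proof}

\end{document}
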